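\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\M{\mathcal M}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{rem}[equation]{Remark}
\begin{document}

\begin{center}\Large\textbf{Area-minimizing hypercones of arbitrarily large density}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\large\textbf{Abstract.}}
\bigskip

We show that the density of an area-minimizing hypercone has no upper bound independent of the dimension. This holds even among cones that are smooth outside finitely many rays and have density less than 2 away from the vertex. The main step is a general minimality theorem: when $N$ is large, every embedded $O(N+1)$-invariant minimal hypercone in $\R^3\times\R^{N+1}$ with bounded density and bounded equivariant index is area-minimizing. No curvature bound is assumed, so the theorem applies to cones obtained by min-max. In place of a calibration we adapt the stopping time argument of X.~Liang, and we use mean curvature flow to identify what is seen at the critical scale.

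\section{Introduction and preliminaries}

\subsection{Introduction}

Solutions of Plateau's problem in codimension one can have singular points, and their blow-up limits at these points are area-minimizing cones. To know how complicated a singularity can be, one has to know which cones occur. By an area-minimizing hypercone we mean a cone $C\subset\R^{n+1}$ which is the boundary of a set of locally least perimeter; in particular it has multiplicity one. Its simplest invariant is the density
\[\Theta(C)=H^n(C\cap B(0,1))/H^n(\R^n\cap B(0,1)).\]

The first singular example is the Simons cone, whose minimality was proved by Bombieri, De Giorgi and Giusti \cite{BDG}. Lawson \cite{La}, Ferus and Karcher \cite{FK}, Lawlor \cite{Lw}, and Tang and Zhang \cite{TZ} treated other cones over isoparametric hypersurfaces. These lie in algebraic hypersurfaces of degree at most 12, so their densities are bounded. Quite recently Cui \cite{Cu2} and Zhang \cite{Zh} obtained non-isoparametric examples. Their links are generated by curves, and minimality comes from curvature bounds and Lawlor's criterion. Cui \cite{Cu1} has also studied minimal hypercones by means of subcalibrations.

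Lower bounds for the density have received much attention. Ilmanen and White \cite{IW} proved that $\Theta(C)>\sqrt2$ for topologically nontrivial cones with an isolated singularity, in all dimensions. From above, comparison with half of the unit sphere gives only $\Theta(C)=O(\sqrt n)$. Is there an upper bound that does not depend on $n$? To our knowledge this question has not been answered. We show that there is none, even when the cone has only very mild singularities away from its vertex.

\begin{thm}\label{density}
For every $K>1$ and every sufficiently large $n$, there is an area-minimizing hypercone $C\subset\R^{n+1}$ with $\Theta(C)>K$. It is smooth outside the origin and at most finitely many rays, and its density at each point other than the origin is less than $2$.
\end{thm}

This is a consequence of two more precise results. Let $\Sp^3_+$ be the set of unit vectors $(x,y)\in\R^3\times\R$ with $y>0$. For $N\ge2$, an \emph{$N$-profile} is a nonempty smooth surface $S$ without boundary, properly embedded in $\Sp^3_+$, such that
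\[\Theta(S):=\frac{N+1}{2\pi}\int_Sy^N\,dH^2<\infty\]
and $S$ is critical for this functional. Its index is the Morse index for compactly supported variations. We set
\[M(S)=\{tz:\ t>0,\ z\in S\},\qquad C(S)=\overline{\{(x,Y)\in\R^3\times\R^{N+1}:\ (x,|Y|)\in M(S)\}}.\]
Then $C(S)$ is a minimal hypercone of dimension $n=N+3$ and density $\Theta(S)$.

\begin{thm}[minimality in large dimensions]\label{main}
For every $K$ there is an $N_0$ with the following property. If $N\ge N_0$ and $S$ is an $N$-profile with $\Theta(S)\le K$ and index at most $K$, then $C(S)$ is area-minimizing. Moreover $C(S)\cap B(0,1)$ is the only mass-minimizing integral current with its boundary.
\end{thm}

\begin{thm}[existence of profiles]\label{exist}
There is a $c>0$ such that for all integers $N\ge2$ and $p\ge1$ there is an $N$-profile $S$ of index at most $p$ with $cp^{1/3}\le\Theta(S)\le4p$.
\end{thm}

The profiles of Theorem \ref{exist} come from min-max theory. We have no formula for them, and no curvature bound to put into Lawlor's criterion. We use instead the method by which Liang \cite{Li} proved that two almost orthogonal planes in $\R^4$ form an Almgren-minimal set. One assumes that minimality fails along a sequence, stops at the critical scale where the better competitor leaves the cone, and gets a contradiction there from a uniqueness theorem for the limit and a linear estimate. The small parameter, an angle in \cite{Li}, is here $1/N$.

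\begin{rem}
1) Several other ideas are borrowed. The passage from minimal hypersurfaces of large dimension to mean curvature flow is close to Ilmanen's elliptic regularization \cite{Il1}, and Davey \cite{Da} used such limits to derive parabolic monotonicity formulas. Theorem \ref{exist} is a version for finite $N$ of the construction of self-shrinkers of large entropy by Sun, Wang and Zhou \cite{SWZ}. The truncated barrier of Section 3 is related to Lawlor's vanishing calibrations.

2) We do not prove that the singular rays in Theorem \ref{density} are absent. They are absent if Ilmanen's conjecture on cylindrical ends of self-shrinkers is true; see Proposition \ref{isolated}. Our argument gives no value for $N_0$.
\end{rem}

Here is how Theorem \ref{main} is proved. Take profiles $S_N$, with $N\to\infty$, for which it fails. A minimizer with the same boundary as the cone projects to a set $Z_N$ in the half-space $\{y>0\}\subset\R^4$. The natural unit of length at height $y$ is $y/N$, since the weight $y^N$ changes by a bounded factor over this distance. We allow $Z_N$ a deviation from $M(S_N)$ of $(r/y)^{N/8}$ in this unit, and decrease $r$ until the bound is attained at a point $o_N$. Then we blow up at $o_N$.

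To find the limit of the cones, we regard $-y^2/2N$ as a time. The cones then converge to the mean curvature flow of a self-shrinker in $\R^3$. This flow may have a large Gaussian density at the origin of space-time, but at any other point its density is at most that of a cylinder. By monotonicity the same bound holds at the critical scale. So our blow-up is empty, a hyperplane, or the product of a bowl soliton and a line. Each of these sets has a uniqueness property which forbids the deviation seen at $o_N$.

The article is arranged as follows. Subsection 1.2 collects notation and the results that we quote. Section 2 contains estimates on the bowl, and Section 3 the uniqueness theorem. Theorem \ref{exist} is proved in Section 4. We choose the critical point $o_N$ in Section 5, and identify the blow-up of the cones in Section 6. Section 7 treats small deviations, and the proofs are completed in Section 8.

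\subsection{Preliminaries}

\noindent$\bullet$ $H^d$ is Hausdorff measure, and $d(z,E)$ is the distance from $z$ to $E$, with $d(z,\emptyset)=\infty$.

\noindent$\bullet$ The \emph{axis} is $\R^3\times\{0\}\subset\R^3\times\R^{N+1}$.

\noindent$\bullet$ $g_N=\frac{N+1}{2\pi}y^Ng_{\Sp^3}$. Thus $N$-profiles are $g_N$-minimal surfaces, and $\Theta(S)$ is their area.

\noindent$\bullet$ A \emph{shrinker} is a properly embedded surface in $\R^3$ which is minimal for $g_\infty=\frac1{4\pi}e^{-|\xi|^2/4}|d\xi|^2$. Its Gaussian area and its index refer to this metric.

\noindent$\bullet$ The \emph{entropy} of a $d$-dimensional surface $E$ is $\sup_{z_0,\tau}(4\pi\tau)^{-d/2}\int_Ee^{-|z-z_0|^2/4\tau}$. The entropy of a round cylinder in $\R^3$ is $\Lambda=\sqrt{2\pi/e}<2$. Shrinkers have finite entropy, hence bounded area ratios \cite{DX,CM}.

\medskip

In the chart $\xi\mapsto(\xi,\sqrt{2N})/\sqrt{2N+|\xi|^2}$ of $\Sp^3_+$ we have $y^N=(1+|\xi|^2/2N)^{-N/2}$, and therefore
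\be\label{gauss} g_N\to g_\infty\ \mbox{ smoothly on compact subsets of }\R^3.\ee

\begin{lem}\label{basic}
Let $S$ be an $N$-profile. Then $S$ is unstable, and $C(S)$ is a stationary boundary in $\R^{N+4}$.
\end{lem}

\begin{proof}
On $\Sp^3$ the Hessian of $y$ is $-yg_{\Sp^3}$. If $\chi$ vanishes near $0$, the first variation along $\chi(y)\nabla y$ gives
\[\int_Sy^N\Big(\chi'|\nabla^Sy|^2-2y\chi+N\frac{1-y^2}{y}\chi\Big)=0.\]
Take $\chi=\eta(y/\epsilon)/y$, where $\eta$ increases from $0$ to $1$ on $[1,2]$. We drop the nonnegative term containing $\eta'$ and let $\epsilon\to0$, to get
\be\label{cap}(N-1)\int_Sy^{N-2}\le(N+2)\int_Sy^N.\ee
The second variation is a positive multiple of
\[\int_Sy^N\Big(|\nabla u|^2-\big(|A|^2+N+2+Ny^{-2}(\partial_\nu y)^2\big)u^2\Big).\]
By \eqref{cap} this is negative for $u=\eta(y/\epsilon)$ and $\epsilon$ small.

Off the axis, $C(S)$ is a smooth minimal hypersurface. By \eqref{cap} the function $1/|Y|$ is locally integrable on it, so the same cutoff shows that it is stationary across the axis. Since $\Sp^3_+$ is simply connected, $S$ separates it into two open sets, one on each side of $S$. Hence $C(S)$ is a boundary off the axis. The axis is $H^{N+3}$-null, so $C(S)$ is the boundary of a set of locally finite perimeter.
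\end{proof}

For a unit vector $\nu\in\R^4$ and a function $b$, we write $\nabla^\nu\varphi$ for the projection of $\nabla\varphi$ on $\nu^\perp$, and
\[\M^b_\nu\varphi=\Delta\varphi-D^2\varphi(\nu,\nu)+b\,\partial_4\varphi .\]
The next notion is of the type used in \cite{AS,Wh2}.

\begin{defn}
A set $Z\subset\R^4$ \emph{satisfies the maximum principle with drift $b$ outside $M$} if, whenever $\varphi$ is smooth near $z\in Z\setminus M$ and $\varphi|_Z$ has a local maximum at $z$, there is a unit vector $\nu$ with $\nabla^\nu\varphi(z)=0$ and $\M^b_\nu\varphi(z)\le0$.
\end{defn}

We use the basic theory of varifolds and minimizing currents \cite{Si}, and the following results. The first is Sharp's compactness theorem, whose proof is local.

\begin{thm}[compactness, \cite{Sh}]\label{compact}
Let $\Omega$ be a simply connected $3$-manifold. Let $g^j$ be metrics on an exhaustion of $\Omega$ which converge smoothly on compact sets to a metric $g$. Let $S^j$ be properly embedded $g^j$-minimal surfaces with locally bounded areas and index at most $K$. Then a subsequence converges, as varifolds and locally in Hausdorff distance, to a properly embedded $g$-minimal surface, possibly empty, with integer multiplicities. Components of multiplicity at least $2$ are stable. If all multiplicities are $1$, the convergence is smooth and the limit has index at most $K$.
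\end{thm}

\begin{thm}[widths]\label{widths}
The $p$-widths $\omega_p(g)$ of a metric $g$ on $\Sp^3$ have the following properties.

(1) They are continuous in $g$ \cite{IMN}.

(2) If all level sets of some Morse function have area at most $a$, then $\omega_p(g)\le pa$. If $(\Sp^3,g)$ contains a smooth domain which is $L$-bi-Lipschitz to the unit ball, then $\omega_p(g)\ge c(L)p^{1/3}$ \cite{Gu,MN,LMN}.

(3) If $g$ is bumpy, $\omega_p(g)$ is the area of a closed embedded minimal surface of multiplicity one and index at most $p$ \cite[Theorem A]{Zo}. Bumpy metrics are $C^\infty$-dense \cite{Wh1}.
\end{thm}

\begin{thm}[index and harmonic forms, \cite{IRS}]\label{irs}
Let $\Sigma$ be a connected noncompact shrinker. Let $\mathcal H$ be the space of closed $1$-forms $\omega$ with $d^*(e^{-|\xi|^2/4}\omega)=0$ and $\int_\Sigma|\omega|^2e^{-|\xi|^2/4}<\infty$. Then
\[2\,{\rm genus}(\Sigma)\le\dim\mathcal H\le3\,{\rm index}(\Sigma).\]
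\end{thm}

\begin{thm}[ends of shrinkers, {\cite[Theorem 1.1]{Wa}}]\label{ends}
Let $E$ be an end of a shrinker of finite topology. As $t\to+\infty$, either $t^{-1}E$ converges in $C^\infty_{loc}(\R^3\setminus\{0\})$ to a cone with smooth embedded link, or for some $v\ne0$ the surfaces $E-tv$ converge in $C^\infty_{loc}(\R^3)$ to the cylinder of radius $\sqrt2$ around $\R v$. In the second case we call $E$ cylindrical.
\end{thm}

\begin{thm}[translators of low entropy, {\cite[Theorem 1.2]{CHH}}; see also \cite{He}]\label{low}
Let $v\in\R^3$. A nonempty properly embedded surface in $\R^3$ with $\vec H=v^\perp$ and entropy at most $\Lambda$ is a plane parallel to $v$ or, if $v\neq0$, a rotationally symmetric bowl with velocity $v$.
\end{thm}

\section{Estimates on the bowl}

The bowl of speed $1$ is the graph of the radial function $U(r)$ on $\R^2$ whose derivative $q=U'$ solves
\be\label{ode}q'=(1+q^2)(1-q/r),\qquad q=r/2+r^3/32+O(r^5)\ \mbox{ near }0.\ee
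We set $W=\sqrt{1+q^2}$.

\begin{lem}\label{bowl}
For $r>0$ we have $r/2<q<r$, $\ 0<q'\le\frac34W$, and $q/r\le\frac12W$.
\end{lem}

\begin{proof}
At a first point where $q=r$ we would have $q'=0$. At a first point where $q=r/2$ we would have $q'>1/2$. Both are impossible, so $r/2<q<r$, and then $q'>0$. Equation \eqref{ode} gives $(rq/W)'=r/W\le r$, whence $q/r\le W/2$.

The function $\alpha=q'/W=W(1-q/r)$ equals $1/2$ at $0$. Suppose that it reaches $c=3/4$, and consider the first point where it does. There $c/W=1-q/r<1/2$, so $W>2c$ and $cW>1$. Also $W'=cq$ and $W/r=(W-c)/q$, which gives
\[qW\alpha'=c^2(W^2-1)+(W-c)(W-c-cW^2)=-W(cW-1)(W-2c)<0.\]
This is impossible at such a first point.
\end{proof}

In this section and the next, $h$ is the fourth coordinate of $z\in\R^4$, and $\M_\nu=\M^1_\nu$.

\begin{defn}
A \emph{model set} $T\subset\R^4$ is the empty set, a hyperplane parallel to $e_4$, or a translate of
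\be\label{tilt}\{(z',t,s)\in\R^2\times\R\times\R:\ t=a^{-1}U(a|z'|)\}.\ee
Here $0<a\le1$, and $(z',t,s)$ are orthonormal coordinates in which $e_4=a\partial_t+\sqrt{1-a^2}\,\partial_s$.
\end{defn}

A nonempty model set is minimal for the weight $e^h$. Its Jacobi operator is
\[L_T=\Delta_T+\nabla^Th\cdot\nabla^T+|A|^2.\]
After a translation, $T=\{\lambda=0\}$, where $\lambda$ is a linear function with unit gradient or $\lambda=t-a^{-1}U(a|z'|)$.

\begin{lem}\label{key}
We have $1\le|\nabla\lambda|\le\sqrt{1+|z|^2}$, and
\be\label{threequarters}|\M_\nu\lambda|\le\tfrac34|\nabla^\nu\lambda|\quad\mbox{ for every unit vector }\nu.\ee
On $T$, the function $J=1/|\nabla\lambda|$ satisfies $L_TJ=0$ and $|\nabla^T\log J|\le\frac38$.
\end{lem}

\begin{proof}
Only the case \eqref{tilt} needs a proof. There $|\nabla\lambda|=W(a|z'|)$, and the first claim follows from $q<r$. Set $X=\nabla\lambda/|\nabla\lambda|$. The level sets of $\lambda$ are translates of $T$, hence minimal for $e^h$, so $\M_X\lambda=0$. Therefore
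\[\M_\nu\lambda=D^2\lambda(X,X)-D^2\lambda(\nu,\nu).\]
By Lemma \ref{bowl}, $0\le-D^2\lambda\le\frac34|\nabla\lambda|\,{\rm Id}$. The matrix $X\otimes X-\nu\otimes\nu$ has eigenvalues $0,0$ and $\pm|\nabla^\nu\lambda|/|\nabla\lambda|$. This proves \eqref{threequarters}.

The function $J$ is the normal component of the translation $\partial_t$, so $L_TJ=0$. Finally $|\nabla^T\log J|=aqq'/W^3\le\frac34q/W^2\le\frac38$.
\end{proof}

\section{Uniqueness of the model sets}

We prove that a competitor which approaches a model set exponentially as $h\to+\infty$ lies in it. The second part of the theorem is the linearized statement.

\begin{thm}[uniqueness]\label{unique}
Let $T$ be a model set and $c_0>0$.

(1) Let $Z\subset\R^4$ be closed and satisfy the maximum principle with drift $1$ outside $T$. If $\min\{1,d(z,T)\}\le c_0e^{-h/8}$ on $Z$, then $Z\subset T$.

(2) Let $v$ be upper semicontinuous on $T$, with $0\le v\le c_0e^{-h/8}$. Suppose that $L_T\zeta(z)\ge0$ whenever $\zeta$ is smooth, $\zeta\ge v$ near $z$, and $\zeta(z)=v(z)>0$. Then $v=0$.
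\end{thm}

\begin{proof}
A translation only changes $c_0$, so we may use the function $\lambda$ of Section 2. Let $L$ be large; the constants $C$ below do not depend on $L$. Set
\[g=h/8-L^{-1}\sqrt{1+|z|^2}.\]
Since $\M_\nu h=1$, we have for all $\nu$
\be\label{gain}\M_\nu g-\tfrac34|\nabla^\nu g|-|\nabla^\nu g|^2\ge\tfrac18-\tfrac3{32}-\tfrac1{64}-\tfrac CL=\tfrac1{64}-\tfrac CL.\ee

(1) Suppose that $Z\not\subset T$. If $T$ is empty, $h$ is bounded above on $Z$. Then $g|_Z$ attains its maximum, in contradiction with \eqref{gain}.

Now let $T\ne\emptyset$. Fix a smooth, concave, nondecreasing function $\psi$ on $[0,\infty)$, with $\psi(u)=u$ for $u\le1/2$ and $\psi$ constant for $u\ge1$. Outside $T$ define
\[l=\log|\lambda|,\qquad\mu=\log\big(L\sqrt{L^2+|z|^2}\big),\qquad u=e^{l-\mu},\qquad\Phi=\log\psi(u)+g.\]
The first two derivatives of $\mu$ are bounded by $C/L$. The bound on $|\nabla\lambda|$ gives $\psi(u)\le C\min\{1,d(z,T)\}$, so $e^\Phi\le Cc_0e^{-|z|/L}$ on $Z\setminus T$. Also $\Phi\to-\infty$ at points of $T$. Hence $\Phi$ attains its maximum on $Z\setminus T$.

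We compute at this maximum, with the vector $\nu$ given by the maximum principle. Set $\kappa=u\psi'(u)/\psi(u)\in[0,1]$ and $w=\nabla^\nu(l-\mu)$. Then $\kappa w=-\nabla^\nu g$, and the chain rule gives
\[\M_\nu\Phi=\kappa\M_\nu l-\kappa\M_\nu\mu+\Big(\kappa-\kappa^2+\frac{u^2\psi''(u)}{\psi(u)}\Big)|w|^2+\M_\nu g.\]
By \eqref{threequarters}, $\M_\nu l\ge-\frac34|\nabla^\nu l|-|\nabla^\nu l|^2$. Since $\kappa|w|\le1$, it follows that
\[\kappa\M_\nu l\ge-\tfrac34\kappa|w|-\kappa|w|^2-C/L.\]
The term with $\psi''$ vanishes unless $1/2\le u\le1$, and in that case $|w|\le2e^{-\mu}|\nabla\lambda|+|\nabla\mu|\le C/L$. Altogether,
\[0\ge\M_\nu\Phi\ge\M_\nu g-\tfrac34|\nabla^\nu g|-|\nabla^\nu g|^2-C/L.\]
This contradicts \eqref{gain} for large $L$.

(2) Suppose that $v\ne0$. The function $ve^g/J$ is upper semicontinuous, and tends to $0$ at infinity by Lemma \ref{key}. Let $m>0$ be its maximum. Then $\zeta=mJe^{-g}$ touches $v$ from above. If $\nu$ is the normal to $T$, minimality gives $\Delta_Tg+\nabla^Th\cdot\nabla^Tg=\M_\nu g$. Hence
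\[L_T\zeta=-\zeta\big(\M_\nu g+2\nabla^T\log J\cdot\nabla^\nu g-|\nabla^\nu g|^2\big).\]
This is negative for large $L$, by Lemma \ref{key} and \eqref{gain}, contrary to the hypothesis.
\end{proof}

\section{Existence of profiles}

In this section we prove Theorem \ref{exist}. Fix $N$ and $p$. The metric $g_N$ is incomplete, so we approximate it by metrics on a closed manifold.

Write $y=\sin\phi$ and $c_N=\sqrt{(N+1)/2\pi}$. Then $g_N=dr^2+f(r)^2g_{\Sp^2}$, where
\[r=c_N\int_0^\phi\sin^{N/2},\qquad f=c_N\sin^{N/2}\phi\,\cos\phi,\qquad f'(r)=\frac{N\cos^2\phi}{2\sin\phi}-\sin\phi .\]
Thus $f(0)=0$, $f''<0$ in the interior, and $f'$ decreases from $+\infty$ to $-1$. Define $r_*$ by $f'(r_*)=1$, and take $r_j\to0$ with $0<r_j<r_*/2$. Choose smooth functions $f_j$, defined for $r\ge a_j$ with some $a_j<r_j$, such that
\[f_j=f\mbox{ for }r\ge r_j,\qquad f_j'\ge1\mbox{ on }[a_j,r_*],\qquad f_j(r)=r-a_j\mbox{ near }a_j.\]
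Then $g^j=dr^2+f_j^2g_{\Sp^2}$ is a smooth $O(3)$-invariant metric on $\Sp^3$.

\begin{lem}\label{closed}
For large $j$ there is a closed embedded $g^j$-minimal surface $S^j$ of index at most $p$, with area between $cp^{1/3}$ and $4p$. The constant $c>0$ is universal.
\end{lem}

\begin{proof}
No connected closed embedded $g^j$-minimal surface is stable. Indeed, if it is a level sphere of $r$, it lies at the nondegenerate maximum of $f$. Otherwise some rotation induces a nonzero Jacobi field on it. This field has integral zero by the divergence theorem, so it changes sign, and the first eigenvalue is negative.

Approximate $g^j$ by bumpy metrics, and apply Theorems \ref{widths} and \ref{compact}. The limit has multiplicity one, index at most $p$ and area $\omega_p(g^j)$.

The level spheres have area at most $2(N+1)\max y^N(1-y^2)\le4$, so $\omega_p(g^j)\le4p$. For large $j$ we have $g^j=g_N$ on the ball $\{|\xi|\le1\}$ of the chart \eqref{gauss}. On this ball $g_N$ is comparable to the Euclidean metric, uniformly in $N$. This gives the lower bound.
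\end{proof}

\begin{lem}\label{noloss}
For $r_j\le t\le r_*/2$, the area of $S^j\cap\{r<t\}$ is at most $C(N,p)f(t)^2$.
\end{lem}

\begin{proof}
The covariant derivative of $f_j\partial_r$ is $f_j'\,{\rm Id}$. Hence, for almost every $t\le r_*$,
\[I(t):=\int_{S^j\cap\{r<t\}}2f_j'=f_j(t)\int_{S^j\cap\{r=t\}}|\nabla^{S^j}r|.\]
The function $I$ is nondecreasing, and the coarea formula gives $I'\ge2f_j'I/f_j$. So $I/f_j^2$ is nondecreasing. The coarea formula also gives $\int_{r_*/2}^{r_*}I\le4pf(r_*)$, which bounds $I(r_*/2)$. Since $f_j'\ge1$, the area in the statement is at most $I(t)/2$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{exist}.} Apply Theorem \ref{compact} to the $S^j$ in $\Omega=\Sp^3_+$. By Lemmas \ref{closed} and \ref{noloss}, the limit $S$ has $g_N$-area between $cp^{1/3}$ and $4p$, counted with multiplicities. Each of its components is an $N$-profile, and is unstable by Lemma \ref{basic}. So all multiplicities are $1$, and the index is at most $p$.\qed

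\section{Critical height}

We turn to Theorem \ref{main}, and assume that it fails for some $K$. Then for a sequence of integers $N\to\infty$ we have $N$-profiles $S_N$ with density and index at most $K$, and mass-minimizing integral currents $V_N$ which have the same boundary as $C(S_N)\cap B(0,1)$ but differ from it. We pass to subsequences without changing notation.

Set $M_N=M(S_N)$ and $C_N=C(S_N)$. The support of $V_N$ lies in $\overline B(0,1)$. Its projection
\[Z_N=\{(x,|Y|):\ (x,Y)\in{\rm spt}\,V_N,\ Y\ne0\}\]
is bounded, and closed in $\{y>0\}$. We do not assume that $V_N$ has any symmetry.

\begin{lem}\label{mp}
The set $Z_N$ is not contained in $M_N$. It satisfies the maximum principle with drift $N/y$ outside $M_N$.
\end{lem}

\begin{proof}
The difference of the two currents is the boundary of a compactly supported integer-valued $BV$ function. If $Z_N\subset M_N$, this function is locally constant outside $(C_N\cup\mbox{axis})\cap\overline B(0,1)$. This set is Lebesgue-null and has connected complement. So the function is zero, a contradiction.

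Suppose that a smooth function $\tilde\varphi$ on $\R^{N+4}$ has a local maximum on ${\rm spt}\,V_N$ at $P\notin C_N$. We claim that ${\rm tr}_\Pi D^2\tilde\varphi(P)\le0$ for some hyperplane $\Pi$ orthogonal to $\nabla\tilde\varphi(P)$. If not, subtract $|\cdot-P|^4$ to make the maximum strict. For large $k$, the function $\Phi=e^{k\tilde\varphi}$ has ${\rm tr}_\Pi D^2\Phi>0$ near $P$ for every hyperplane $\Pi$. Take $c$ slightly less than $\Phi(P)$. The field $(\Phi-c)_+^2\nabla\Phi$, restricted to a small ball around $P$, then contradicts the stationarity of $V_N$.

Apply the claim to $\tilde\varphi(x,Y)=\varphi(x,|Y|)$. If $\nabla\varphi\ne0$, it says that $\M_\nu^{N/y}\varphi\le0$ for $\nu=\nabla\varphi/|\nabla\varphi|$. If $\nabla\varphi=0$, then $D^2\tilde\varphi=D^2\varphi\oplus0$, and the claim gives $\Delta\varphi\le\max\{\beta,0\}$, where $\beta$ is the largest eigenvalue of $D^2\varphi$. An eigenvector for $\beta$ can then be taken as $\nu$, whatever the sign of $\beta$.
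\end{proof}

For $z=(x,y)$ with $y>0$, we measure the deviation from the cone by
\[\delta(z)=\min\Big\{1,\ \frac Ny\,d(z,M_N)\Big\}.\]
The \emph{critical height} $r_N$ is the smallest $r$ such that $\delta(z)\le(r/y)^{N/8}$ on $Z_N$. Equivalently, $r_N=\sup_{Z_N}y\,\delta^{8/N}$. It is positive by Lemma \ref{mp}. Since $\delta\le1$, the supremum is attained at some $o_N=(x_N,y_N)\in Z_N$. Set
\[\delta_N=\delta(o_N)>0,\qquad M'_N=\frac N{y_N}(M_N-o_N),\qquad Z'_N=\frac N{y_N}(Z_N-o_N).\]
We call $h$ the fourth coordinate after this rescaling, so that $y=y_N(1+h/N)$. The construction gives the following.

\begin{pro}\label{critical}
The set $Z_N'$ satisfies the maximum principle with drift $b_N=(1+h/N)^{-1}$ outside $M_N'$. It contains $0$, and
\be\label{stop}\min\{1,\ b_N\,d(z,M_N')\}\le\delta_N(1+h/N)^{-N/8}\quad\mbox{ for }z\in Z'_N,\ee
with equality at $z=0$.
\end{pro}

\section{Density estimates and regularity of $M_N$}

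We have no control on the position of $o_N$, which may be extremely close to the axis. This does not matter for the next proposition, which is the goal of this section.

\begin{pro}\label{model}
A subsequence of $M_N'$ converges to a model set $T$, smoothly on compact sets and with multiplicity one.
\end{pro}

\subsection{The limit shrinker}

Let $\Sigma_N\subset\R^3$ be the image of $S_N$ in the chart \eqref{gauss}. By Theorem \ref{compact}, a subsequence converges to a shrinker $\Sigma$ of Gaussian area at most $K$. Its Jacobi operator is $L_\Sigma=\Delta-\frac12\xi\cdot\nabla+|A|^2+\frac12$, so cutoffs of the constant $1$ show that each component is unstable. Therefore the convergence is smooth with multiplicity one, the index of $\Sigma$ is at most $K$, and $\Sigma$ has finitely many components.

\begin{lem}\label{topology}
$\Sigma$ has finite topology.
\end{lem}

\begin{proof}
We may assume $\Sigma$ connected and noncompact. Its genus is finite by Theorem \ref{irs}. We use the same theorem to bound the number of ends (compare \cite{SW}).

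Since the index is finite, $\Sigma$ is stable outside a compact set. Schoen's curvature estimate for stable surfaces \cite{Sc}, applied in balls of radius $(1+|\xi|)^{-1}$, gives $|A|\le C(1+|\xi|)$. So there is a locally finite family of graphical discs in $\Sigma$, of radii $c(1+|\xi|)^{-1}$ and with bounded overlap, such that the discs of half the radius cover $\Sigma$.

Suppose that the complement of a smooth compact domain has distinct unbounded components $E_0,\dots,E_m$. Fix $i\ge1$. Choose distinct discs $D_k$, $k\in\mathbb Z$, which go to infinity in $E_0$ as $k\to-\infty$ and in $E_i$ as $k\to+\infty$, and such that consecutive half-discs meet. Let $\beta_k$ be a bump $2$-form of integral $1$ in $D_k\cap D_{k+1}$, at the scale of these discs. Solve $d\alpha_k=\beta_k-\beta_{k-1}$ with $\alpha_k$ compactly supported in $D_k$ and $|\alpha_k|\le C(1+|\xi|)$.

The form $\omega_i=\sum_k\alpha_k$ is closed and square integrable for the Gaussian weight. By Stokes' formula, its period on $\partial E_j$ is $1$ for $j=i$, and $0$ for the other $j\ge1$. Project $\omega_i$ on the orthogonal complement of $dC_c^\infty(\Sigma)$ in the weighted $L^2$ space. This gives an element of $\mathcal H$. It has the same periods, since periods are pairings with compactly supported closed forms. Hence $m\le\dim\mathcal H\le3K$.
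\end{proof}

For $x_0\in\R^3$, $\sigma_0\ge0$ and $\tau>0$, set
\[F(x_0,\sigma_0,\tau)=\frac1{4\pi\tau}\int_{\sqrt{\sigma_0^2+\tau}\,\Sigma}e^{-|x-x_0|^2/4\tau}\,dH^2.\]
This is Huisken's Gaussian ratio for the flow $\sqrt{-t}\,\Sigma$ at the point $(x_0,-\sigma_0^2)$.

\begin{lem}\label{flowdensity}
If $(x_0,\sigma_0)\ne0$, then $\limsup_{\tau\to0}F(x_0,\sigma_0,\tau)\le\Lambda$. If $\Sigma$ has no cylindrical end, $\Lambda$ can be replaced by $1$.
\end{lem}

\begin{proof}
For $\sigma_0>0$ the bound is $1$, because $\Sigma$ is smooth and embedded with bounded area ratios. For $\sigma_0=0$, $F$ is the Gaussian area of $\Sigma-\tau^{-1/2}x_0$. By Lemma \ref{topology} and Theorem \ref{ends}, for each of the finitely many ends $E$, the surfaces $E-e^{s/2}x_0$ converge smoothly as $s\to\infty$. The limit is empty, a plane containing $\R x_0$, or, for a cylindrical end, the cylinder of radius $\sqrt2$ around $\R x_0$. It is enough to show that at most one end has a nonempty limit.

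Two different nonempty limits would cross transversally, which embeddedness forbids. Suppose that two ends have the same nonempty limit $\Pi$. Their translates solve the rescaled mean curvature flow in the time $s$. For large $s$ they give disjoint normal graphs over $\Pi\cap\overline B(0,5)$. The difference $w>0$ of the two graph functions tends to $0$, and solves a linear equation $\partial_sw=L_sw$ whose coefficients tend to those of $L_\Pi$. The function $\chi=25-|\xi|^2$ satisfies
\[L_\Pi\chi\ge|\xi|^2-4+\chi/2\ge\chi/4+2\quad\mbox{ on }\Pi\cap\overline B(0,5).\]
So $e^{s/4}\chi$ is a subsolution for large $s$, and it vanishes on the boundary. The maximum principle gives $w\ge ce^{s/4}\chi$ for some $c>0$, a contradiction.
\end{proof}

\subsection{Gaussian ratios of the cones}

For $z_0=(x_0,y_0)$ with $y_0\ge0$, choose $P_0=(x_0,Y_0)$ with $|Y_0|=y_0$, and set
\[F_N(z_0,\tau)=(4\pi\tau)^{-(N+3)/2}\int_{C_N}e^{-|P-P_0|^2/4\tau}\,dH^{N+3}(P).\]
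This is an average of the mass ratios of $C_N$ in the balls $B(P_0,s\sqrt\tau)$, against a probability measure in $s$ that does not depend on $\tau$. By Lemma \ref{basic} and the monotonicity formula, $F_N$ is nondecreasing in $\tau$. It lies between the density of $C_N$ at $P_0$ and $\Theta(S_N)\le K$.

Let $G$ be a standard Gaussian vector in $\R^{N+1}$, and let $k$ be the probability density of $|Y_0+\sqrt{2\tau}\,G|$. Integration over the orbits of $O(N+1)$ gives
\be\label{orbit}F_N(z_0,\tau)=\frac1{4\pi\tau}\int_{M_N}e^{-|x-x_0|^2/4\tau}\,k(y)\,dH^3.\ee

\begin{lem}\label{macro}
Let $z_N=(\bar x_N,\sqrt{2N}\sigma_N)$, with $\bar x_N\to x_0$ and $\sigma_N\to\sigma_0$. Then $F_N(z_N,\tau)\to F(x_0,\sigma_0,\tau)$ for each $\tau>0$. Consequently, if $(x_0,\sigma_0)\ne0$ and $\tau_N\to0$,
\be\label{small}\limsup_{N\to\infty}F_N(z_N,\tau_N)\le\Lambda.\ee
If $\Sigma$ has no cylindrical end, $\Lambda$ can be replaced by $1$.
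\end{lem}

\begin{proof}
Parametrize $M_N$ by $(\sigma\xi,\sqrt{2N}\sigma)$, with $\xi\in\Sigma_N$ and $\sigma>0$. Then $dH^3=\sigma^2d\mu_N\,dy$, where
\[\mu_N=\sqrt{1+|\xi^\perp|^2/2N}\ H^2|_{\Sigma_N}.\]
These measures converge weakly to $H^2|_\Sigma$. By \eqref{orbit}, $F_N(z_N,\tau)$ is the expectation of $I_N(\boldsymbol\sigma)$, where
\[I_N(\sigma)=\frac{\sigma^2}{4\pi\tau}\int e^{-|\sigma\xi-\bar x_N|^2/4\tau}d\mu_N(\xi),\qquad\boldsymbol\sigma=\Big|\sigma_Ne_1+\sqrt{\tau/N}\,G\Big|.\]
By the law of large numbers, $\boldsymbol\sigma^2\to\sigma_0^2+\tau$ in probability.

First use this formula with $\tau=1$ and centers $(x,0)$, and integrate the bound $F_N\le K$ over $|x|\le2R+1$. For large $N$ we have $1/2\le\boldsymbol\sigma\le2$ with probability at least $1/2$. Hence $\mu_N(B(0,R))\le CR^3$ for all $R\ge1$, with $C$ independent of $N$.

Return to the given centers. The last bound shows that $I_N$ converges, locally uniformly on $(0,\infty)$, to the corresponding integral over $\Sigma$, and that $I_N(\sigma)\le C(\sigma^2+\sigma^{-1})$. The expectation of $\boldsymbol\sigma^4$ is bounded. So is that of $\boldsymbol\sigma^{-2}$: it is largest for $\sigma_N=0$, where it equals $N/((N-1)\tau)$. Thus the variables $I_N(\boldsymbol\sigma)$ are uniformly integrable, and the first claim follows. The rest comes from monotonicity in $\tau$ and Lemma \ref{flowdensity}.
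\end{proof}

\noindent\textbf{Proof of Proposition \ref{model}.} Since $M_N$ is a cone, $M_N'$ is unchanged when $o_N$ is multiplied by a positive number. So in this proof we may assume that $|x_N|^2+y_N^2/2N=1$, and that $(x_N,y_N/\sqrt{2N})$ converges. Then $\ell_N=y_N/N\to0$.

Fix $z_0=(x_0,h_0)\in\R^4$ and $\tau>0$. We apply \eqref{small} with centers $o_N+\ell_Nz_0$ and $\tau_N=\ell_N^2\tau$. After rescaling \eqref{orbit}, this reads
\be\label{micro}\limsup_{N\to\infty}\frac1{4\pi\tau}\int_{M'_N}e^{-|x-x_0|^2/4\tau}k_N(h)\,dH^3\le\Lambda,\ee
where $k_N$ is the density of $|(N+h_0)e_1+\sqrt{2\tau}\,G|-N$. Set $\rho^2=2\tau(G_2^2+\dots+G_{N+1}^2)$. Given $\rho<N+h$, the conditional density at $h$ is at least
\[(4\pi\tau)^{-1/2}\exp\Big(-\big(\sqrt{(N+h)^2-\rho^2}-N-h_0\big)^2/4\tau\Big).\]
Since $\rho^2/2N\to\tau$ in probability, we obtain
\be\label{kernel}k_N(h)\ge(4\pi\tau)^{-1/2}e^{-(h-h_0-\tau)^2/4\tau}-o(1),\ee
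uniformly for bounded $h$. In particular the $M_N'$ have locally bounded measure.

The set $M_N'$ is a cone whose vertex is at distance $|o_N|/\ell_N\ge N$ from $0$. We may assume that $o_N/|o_N|\to e$. The sphere through $0$ centered at the vertex converges to the hyperplane $e^\perp$. It meets $M_N'$ along a dilate of $S_N$, which is minimal for the weight $(1+h/N)^N$ and has index at most $K$. These weights converge smoothly to $e^h$. By Theorem \ref{compact}, the dilates converge to a surface $T'\subset e^\perp$, with multiplicities, which is minimal for $e^h$. This means that $\vec H=v^\perp$ on $T'$, where $v$ is the projection of $e_4$ on $e^\perp$. The sets $M_N'$ converge to $T=T'+\R e$.

By \eqref{micro} and \eqref{kernel}, counting multiplicities,
\[(4\pi\tau)^{-3/2}\int_Te^{-|z-z_0-\tau e_4|^2/4\tau}\le\Lambda\quad\mbox{ for all }z_0\mbox{ and }\tau.\]
So $T$, and hence $T'$, has entropy at most $\Lambda<2$. The multiplicity is therefore one and the convergence is smooth. By Theorem \ref{low}, $T'$ is empty, a plane parallel to $v$, or a bowl with velocity $v$. In each case $T$ is a model set, with $a=|v|$ in the last case.\qed

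\section{Argument of linearization}

If $\delta_N\to0$, the limit of $Z_N'$ lies in $T$ and tells us nothing. In this case we divide the deviation by $\delta_N$.

\begin{pro}\label{linear}
Suppose that $\delta_N\to0$. Then $0\in T$, and there is a function $v$ on $T$ with $v(0)=1$ which satisfies the hypotheses of Theorem \ref{unique}(2).
\end{pro}

\begin{proof}
Write $d_N=d(\cdot,M_N')$. By Proposition \ref{critical}, for large $N$ we have $d_N(0)=\delta_N$, and $d_N\le\delta_N(e^{-h/8}+o(1))$ on bounded parts of $Z_N'$. So $0\in T$, and all limits of points of $Z_N'$ lie in $T$.

For $z\in T$, let $v(z)$ be the largest limit of $d_N(z_N)/\delta_N$ along subsequences with $z_N\in Z'_N$ and $z_N\to z$. Set $v(z)=0$ if there is no such subsequence. Then $v$ is upper semicontinuous, $0\le v\le e^{-h/8}$, and $v(0)=1$.

Let $\zeta$ touch $v$ from above at $z$, with $v(z)>0$. By adding $|\cdot-z|^4$ we make the contact strict. Extend $\zeta$ so that it is constant along the normals to $T$. Along a subsequence which realizes $v(z)$, maximize $d_N/\delta_N-\zeta$ on the part of $Z_N'$ in a small closed ball around $z$. The maximum points $z_N$ satisfy
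\[z_N\to z,\qquad d_N(z_N)/\delta_N\to\zeta(z)>0.\]
In particular $z_N\notin M_N'$. Let $s_N$ be the signed distance to $M'_N$ which is positive at $z_N$. By Proposition \ref{model}, a subsequence of $s_N$ converges smoothly near $z$ to a signed distance to $T$. The maximum principle, applied to $s_N-\delta_N\zeta$, gives a unit vector $\nu=\nabla s_N+O(\delta_N)$ with
\be\label{test}\M_\nu^{b_N}s_N\le\delta_N\M^{b_N}_\nu\zeta\quad\mbox{ at }z_N.\ee

Since $D^2s_N\nabla s_N=0$, we have $D^2s_N(\nu,\nu)=O(\delta_N^2)$. The function $\Delta s_N+b_N\partial_4s_N$ vanishes on $M_N'$ by minimality, and its normal derivative there is $-|A|^2+O(1/N)$. So the left side of \eqref{test} is $-\delta_N(|A|^2\zeta(z)+o(1))$. The right side is $\delta_N(\Delta_T\zeta+\nabla^Th\cdot\nabla^T\zeta+o(1))$, evaluated at $z$. We divide by $\delta_N$ and get $L_T\zeta(z)\ge0$.
\end{proof}

\section{Conclusion}

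\noindent\textbf{Proof of Theorem \ref{main}.} Take the sequence of Section 5 and the model set $T$ of Proposition \ref{model}. We may assume that $\delta_N\to\delta_\infty\in[0,1]$. The case $\delta_\infty=0$ is excluded by Proposition \ref{linear} and Theorem \ref{unique}(2).

Suppose that $\delta_\infty>0$. A subsequence of $Z_N'$ converges locally in Hausdorff distance to a closed set $Z$. By \eqref{stop},
\[\min\{1,d(z,T)\}\le\delta_\infty e^{-h/8}\quad\mbox{ on }Z,\]
with equality at $0\in Z$. In particular $0\notin T$.

Let $\varphi|_Z$ have a local maximum at $z\notin T$. Then $\varphi-|\cdot-z|^4$ has local maxima on $Z_N'$ at points $z_N\to z$, and $z_N\notin M_N'$ for large $N$. Taking a limit of the corresponding vectors $\nu$, we see that $Z$ satisfies the maximum principle with drift $1$ outside $T$. Theorem \ref{unique}(1) gives $Z\subset T$, a contradiction.

So for large $N$ the truncated cone is the only minimizer with its boundary. By dilation, $C(S)$ is minimizing in every ball.\qed

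\medskip

\noindent\textbf{Proof of Theorem \ref{density}.} Choose $p$ with $cp^{1/3}>\max\{K,2\}$, and let $S$ be the profile of Theorem \ref{exist} for $N=n-3$. By Theorem \ref{main}, used with the bound $4p$, the cone $C=C(S)$ is area-minimizing for large $n$. Its density exceeds $K$. It remains to describe its singular points, which lie on the axis.

Let $P\ne0$ be singular. A tangent cone at $P$ has the form $\R P\times C'$, where $C'\subset\R^2\times\R^{N+1}$ is an $O(N+1)$-invariant minimizing hypercone which is not a hyperplane. The cone $C'$ is smooth outside $\R^2\times\{0\}$, since a singular point there would generate a singular set of codimension one in $C'$. At a nonzero point of $\R^2\times\{0\}$, a tangent cone to $C'$ is the product of a line and an invariant minimizing hypercone in $\R\times\R^{N+1}$. The link of the latter consists of round spheres, which must be minimal, so it is an equator. Hence $C'$ is smooth outside the origin.

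If singular points of $C\cap\partial B(0,1)$ accumulated at $P$, some tangent cone at $P$ would have a singular point outside $\R P$. We have just excluded this. So the singular set consists of the origin and finitely many rays.

By Otsuki's theorem \cite{Ot,BL}, a closed embedded $O(N+1)$-invariant minimal hypersurface of $\Sp^{N+2}$ is an equator or the Clifford product $\Sp^1\times\Sp^N$. Therefore the density of $C$ at a singular point $P\ne0$ is
\be\label{clifford}\frac{2\pi\,H^N(\Sp^N)}{H^{N+1}(\Sp^{N+1})}\,\frac{N^{N/2}}{(N+1)^{(N+1)/2}}.\ee
This tends to $\Lambda<2$ as $N\to\infty$.\qed

\medskip

We end with a comment on the singular rays. Ilmanen \cite{Il2} conjectured that the round cylinder is the only shrinker with a cylindrical end. Under this conjecture the cones above have an isolated singularity.

\begin{pro}\label{isolated}
Assume that Ilmanen's conjecture holds for shrinkers of finite topology, and fix $K$. Then for large $N$, every $N$-profile $S$ with $2\le\Theta(S)\le K$ and index at most $K$ gives a cone $C(S)$ which is smooth outside the origin.
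\end{pro}

\begin{proof}
Otherwise there is a sequence of such cones with singular points $(x_N,0)$, $|x_N|=1$. They are minimizing for large $N$, so the densities at these points are given by \eqref{clifford} and tend to $\Lambda>1$. The lemmas of Section 6 use only the bounds on density and index. By Lemma \ref{macro}, the limit shrinker $\Sigma$ therefore has a cylindrical end. The same lemma at the origin shows that the Gaussian area of $\Sigma$ is $\lim\Theta(S_N)\ge2>\Lambda$. So $\Sigma$ is not the round cylinder, contrary to the assumption.
\end{proof}

\end{document}
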